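\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sPf}{\operatorname{sPf}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\corank}{\operatorname{corank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\NC}{\mathbf{NC}}
\newcommand{\BR}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Planar maximum matching without randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kasteleyn's Pfaffian method leads to deterministic parallel algorithms for counting and finding {\it perfect} matchings of planar graphs. It breaks down for {\it maximum} matchings, because every uncovered vertex changes the sign of the alternating cycles around it. In this article we prove that a maximum matching of a planar graph can be found in $\NC$, which was open for non-bipartite graphs. The size of a maximum matching and the Gallai--Edmonds decomposition are computed in $\NC^3$. The same holds for graphs embedded in any fixed orientable surface. The possible extensions of a given matching are recorded by the vector of sub-Pfaffians of a single matrix. We do not correct all the signs in this vector. Instead we give an explicit polynomial list of edge weights, for one of which a constant fraction of the rank of the matrix survives all cancellations.
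\end{abstract}

\section{Introduction}

In \cite{KUW,MVV} Karp, Upfal and Wigderson, and Mulmuley, Vazirani and Vazirani, showed how to find a maximum matching in polylogarithmic time on polynomially many processors, using random bits. Whether the random bits can be removed, that is, whether the problem is in $\NC$, is a long-standing question. Svensson and Tarnawski \cite{ST}, extending \cite{FGT}, removed them at the price of quasi-polynomially many processors. Recently bipartite matching was placed in $\NC$ \cite{CGGRT} and general matching in catalytic logspace \cite{CDKMS}.

Planar graphs are the classical test case. Their perfect matchings can be counted in $\NC$ \cite{Kas,Vaz}, and Anari and Vazirani \cite{AV} and Sankowski \cite{San} showed that one can also be found in $\NC$. For maximum matchings an $\NC$ algorithm was known in the bipartite planar case \cite{Hoa}. Datta, Kulkarni, Kumar and Mukherjee \cite{DKKM} reduced the construction of a maximum matching in a general planar graph to the computation of its size $\nu(G)$, and left that problem open. To our knowledge the best deterministic parallel algorithm for it has been the quasi-polynomial one of \cite{ST}.

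The obstruction is one of signs. Kasteleyn orients a plane graph $G$ so that its skew-symmetric adjacency matrix $K$ satisfies
\begin{equation}\label{kast}
\#\{\text{perfect matchings of }G\}=|\Pf K|.
\end{equation}
This works because an alternating cycle encloses an even number of vertices. If some vertices are uncovered, it need not. The orientation can be repaired once we know which faces hold the uncovered vertices, but there are exponentially many possibilities.

In this article we show that {\it maximum matching in planar graphs is in $\NC$}; see Theorem \ref{main}, which also covers surfaces of higher genus. Let $X_0$ be the vertex set of a matching with $\nu(G)-g$ edges. We repair the orientation for $X_0$ only, and write $K(x)$ for the resulting matrix with edge weights $x$. We then construct a list of polynomially many weight vectors such that
\begin{equation}\label{progress}
\max_{x\text{ in the list}}\rank K(x)\ \geq\ |X_0|+g/1100 .
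\end{equation}
A column basis of the best $K(x)$ is the vertex set of a new matching, so $O(\log n)$ rounds of rank computations reach the maximum.

The approach resembles the treatment of holographic algorithms by Landsberg, Morton and Norine \cite{LMN}. They work with an exponentially long signature as the vector of sub-Pfaffians of one small matrix, evaluate the pairing of two such vectors as the Pfaffian of a sum, and control signs by a curve drawn across the graph. Here the signature records which sets of uncovered vertices can be added to $X_0$, and we need only a large set where it is nonzero. That is a question about rank, and it can be answered even though most of the signs are wrong. The pairing formula then controls how the signature responds to a small change of weights.

Several other ingredients have precedents. The sign calculation on a surface is that of \cite{Kas,GL,Tes,CR}, and Pfaffians were used for uncovered vertices lying on few faces in \cite{Cur}. Raising the rank of a symbolic matrix by local changes is due to Geelen \cite{Gee}, and was developed as an approximation method in \cite{BJP}. In those papers the local search is the (sequential) algorithm, while here it occurs only in the analysis. The Appendix uses operator scaling \cite{KN,Gur}. The main new step is Proposition \ref{stableprop}.

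\section{Extensions of a matching as a vector of sub-Pfaffians}\label{setup}

For a matrix $y$ write $y[I,J]$ for the submatrix with rows $I$ and columns $J$, and $y[I]=y[I,I]$. If $y$ is skew-symmetric, its vector of sub-Pfaffians is $\sPf(y)=(\Pf y[I])_I$, with $\Pf y[\emptyset]=1$. For skew-symmetric $y,z$ of the same even size, the pairing formula \cite{Ste,LMN} reads
\begin{equation}\label{pairing}
\Pf(z+y)=\sum_{|I|\text{ even}}(-1)^{|I|/2+\sum_{i\in I}i}\,\Pf z[I]\,\Pf y[I^c].
\end{equation}
We use two more standard facts. If $I$ indexes a basis of the columns of a skew-symmetric matrix $y$, then $y[I]$ is nonsingular. And the vertex sets of a graph that are contained in the vertex set of some matching are the independent sets of a matroid \cite{EF}; we call them {\it coverable}.

Let $G=(V,E)$ be a connected simple graph with $n\geq2$ vertices, cellularly embedded in a closed oriented surface $\Sigma$ of genus $h$. A reader interested only in planar graphs may take $\Sigma$ to be the sphere. Fix a root face and a spanning tree of the dual graph. For each face $f$, let $\gamma_f\subset E$ be the set of edges crossed by the path of this tree from $f$ to the root.

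Call $X\subset V$ {\it matchable} if the induced graph $G[X]$ has a perfect matching. Fix a matchable set $X_0$, possibly empty, and put $T=V\setminus X_0$ and $g=\nu(G)-|X_0|/2$. For each $u\in T$ choose a face incident with $u$ and a point inside it, the {\it mark} of $u$. Orient the edges so that
\begin{equation}\label{orient}
\#\{\text{clockwise edges of }f\}+\#\{\text{marks in }f\}\quad\text{is odd for every face }f.
\end{equation}
An edge with $f$ on both sides counts as one clockwise edge. Such an orientation exists. Indeed, the left hand sides add up to $|E|+|T|\equiv|E|+n \pmod 2$, which has the parity of the number of faces by Euler's formula. So an arbitrary orientation violates \eqref{orient} at an even number of faces $f$, and we reverse the edges in the sum modulo $2$ of the corresponding $\gamma_f$.

For $x\in\BR^E$ let $K(x)$ be the skew-symmetric $V\times V$ matrix with $(v,w)$ entry $x_e$ when $e$ is oriented from $v$ to $w$, and with zeros at non-adjacent pairs. If $K(x)[X]$ is nonsingular then $X$ is matchable. When $K[X_0]$ is nonsingular, form the Schur complement
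\[
S=K[T]-K[T,X_0]\,K[X_0]^{-1}K[X_0,T].
\]
For every $U\subset T$,
\begin{equation}\label{schur}
\Pf K[X_0\cup U]=\pm\Pf K[X_0]\,\Pf S[U],\qquad \rank K[X_0\cup U]=|X_0|+\rank S[U].
\end{equation}
Thus the $2^{|T|}$ ways of extending $X_0$ are recorded by $\sPf(S)$, and the largest $U$ with a nonzero entry has size $\rank S$. If the weights are independent indeterminates, this rank is $2g$. For numerical weights it can be smaller.

\begin{example}\label{cancel}
Draw a square $a,b,c,d$ counterclockwise, a vertex $u$ inside it joined to $a$ and $c$, and a vertex $u'$ outside it joined to $b$. Take $X_0=\{a,b,c,d\}$ and put the mark of $u$ in the face $ucda$. The orientation $ab,bc,cd,ad,ua,uc,bu'$ satisfies \eqref{orient}, and
\[
\Pf K(x)=\pm x_{bu'}(x_{ua}x_{cd}-x_{uc}x_{ad}).
\]
At unit weights $S=0$, although $G$ has a perfect matching.
\end{example}

\section{Local conditions and choice of weights}\label{local}

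For $X\subset V$, a {\it face of $X$} is a component of $\Sigma\setminus G[X]$. The {\it tokens} of $X$ are the marks and the vertices not in $X$. The {\it twist} $t(X)$ is the number of faces of $X$ that contain an odd number of tokens. We estimate twists by grouping tokens, using that a connected subset of $\Sigma$ disjoint from $G[X]$ lies in one face of $X$. For instance, a vertex of $T\setminus X$ and its mark lie in the same face of $X$, and so do the ends of an edge disjoint from $X$. In particular $t(X_0)=0$.

\begin{definition}
A weight vector $x$ is {\it good} if $K(x)[X]$ is nonsingular for every matchable set $X$ with $t(X)\leq10$.
\end{definition}

Goodness is an open condition. It involves exponentially many sets $X$, but it is easy to arrange. Choose $2h$ cycles of the dual graph forming a basis of $H_1(\Sigma;\mathbb Z/2)$, and let $\beta_1,\dots,\beta_{2h}\subset E$ be the sets of edges they cross. List as $\sigma_1,\dots,\sigma_L\in\{\pm1\}^E$ all the vectors that equal $-1$ exactly on a sum modulo $2$ of at most ten of the $\gamma_f$ and any number of the $\beta_i$. If $G$ has $F$ faces, then $L\leq4^h(F+1)^{10}$.

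\begin{lemma}\label{signlemma}
If $X$ is matchable and $t(X)\leq10$, then $\Pf K(\sigma_j)[X]\neq0$ for some $j$.
\end{lemma}

We postpone the proof to \S\ref{signsect}. In Example \ref{cancel}, reversing the signs along a dual path from the face $ucda$ to the outer face removes the cancellation.

Let $\xi(s)\in\mathbb Q[s]^E$ be the polynomial curve of degree less than $L$ with $\xi(j)=\sigma_j$ for $1\leq j\leq L$. By Lemma \ref{signlemma}, each of the Pfaffians in the definition of goodness is a nonzero rational polynomial along $\xi$. Hence {\it $\xi(s)$ is good for every transcendental real $s$.}

\subsection{Comparison with a maximum matching}\label{compare}
The following objects are used only in the analysis. Let $M$ be a perfect matching of $G[X_0]$. Let $M^*$ be a maximum matching obtained from $M$ by augmenting along $g$ disjoint paths. Let $V^*$ be its vertex set and $U=V^*\setminus X_0$, so $|U|=2g$.

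From here through \S\ref{stablesect} all vertex sets are subsets of $V^*$, and neighbors are taken in $G[V^*]$. The vertices outside $V^*$ are grouped with their marks and do not affect twists, so we ignore both. The remaining $2g$ marks are {\it active}. For $Z\subset V^*$, let $m(Z)$ be the number of faces of $Z$ that contain an active mark. If $Z\subset Z'$ then $m(Z)\leq m(Z')$. Let $Z^\circ$ be the set of vertices of $Z$ whose $M^*$-partner also lies in $Z$.

\begin{lemma}\label{closed}
If $x$ is good and $m(Z)\leq10$, then $K(x)[Z^\circ]$ is nonsingular. In particular $\corank K(x)[Z]\leq|Z\setminus Z^\circ|$.
\end{lemma}

\begin{proof}
The set $Z^\circ$ is matched by $M^*$, and the edges of $M^*$ group the other vertices in pairs. So $t(Z^\circ)\leq m(Z^\circ)\leq m(Z)$.
\end{proof}

\begin{lemma}\label{count}
Let $j\geq3$. If $Z_1,\dots,Z_p$ are disjoint, each $G[Z_i]$ is connected, and each $m(Z_i)\geq j$, then $p\leq 2g/(j-2)$.
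\end{lemma}

\begin{proof}
Form a graph whose nodes are the $G[Z_i]$ and the components of the complement of their union. Join a component to $G[Z_i]$ if its closure meets $G[Z_i]$. This graph is connected; choose a spanning tree. Each branch of the tree at $G[Z_i]$ represents a connected subset of $\Sigma\setminus G[Z_i]$, so at least $j$ of the branches contain active marks. The smallest subtree containing all nodes with active marks has at most $2g$ leaves, and each $G[Z_i]$ has degree at least $j$ in it. Hence $p(j-2)\leq2g$.
\end{proof}

The next lemma has no restriction on the number of marked faces.

\begin{lemma}\label{switch}
Let $V^*=W\sqcup R$, and let $G[W]$ have $q$ components. If $x$ is good, then
\[
\corank K(x)[R]\leq|R\setminus R^\circ|+2|U\cap R|+2q .
\]
\end{lemma}

\begin{proof}
Let $M_R$ and $M_R^*$ consist of the edges of $M$ and $M^*$ inside $R$. Their symmetric difference is a union of disjoint paths. Discard the paths with an end in $U$; there are at most $|U\cap R|$ of them. An end of any other path has exactly one of its two partners (in $M$ and in $M^*$) in $W$. Attach it to the component of $G[W]$ containing that partner. The paths now form a multigraph on the $q$ components. By discarding a suitable subset of a spanning forest, hence at most $q$ more paths, we make every degree even.

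Switch $M_R$ along the paths that remain, and let $X\subset R$ be the vertex set of the resulting matching. Each discarded path costs at most one edge in comparison with $M_R^*$, so
\[
|X|\geq|R^\circ|-2|U\cap R|-2q .
\]
It suffices to show that $t(X)=0$, for then $K(x)[X]$ is nonsingular.

The vertices of $U\cap R$ are not in $X$, and we group them with their marks. Form one more group for each component $W'$ of $G[W]$. It consists of $W'$, the marks of $U\cap W'$, and some vertices of $R\setminus U$ adjacent to $W'$, chosen as follows. Before the switch we take the vertices whose $M$-partner is in $W'$. The group is then even, because its vertices are paired by $M$ or with their marks. Switching a path changes the covered set only at its ends. An end attached to $W'$ either becomes covered and leaves the group, or becomes uncovered and joins it. The number of such ends is even. So after the switch the tokens of $X$ are partitioned into even groups, each of which lies in one face of $X$.
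\end{proof}

\section{Maximum matching without randomness}

Good weights prevent a cancellation that involves only a few marks. We now show that they can be adjusted so that most cancellations involving many marks disappear too. The adjustment is found by a sequential search in \S\ref{stablesect}, and in \S\ref{listsect} we replace the search by an explicit list.

\subsection{The rank at stable weights}\label{stablesect}

Call $x$ {\it stable} if no change of at most two of its coordinates increases the rank of $K(x)[V^*]$.

\begin{proposition}\label{stableprop}
If $x$ is good and stable, then $\rank K(x)[V^*]\geq|X_0|+g/3$.
\end{proposition}

Fix such an $x$, and in this subsection abbreviate $K(x)[V^*]$ to $K$. Let $\cN=\ker K$ and $k=\dim\cN$. For a vertex $w$ let $\lambda_w$ be the functional $\psi\mapsto\psi(w)$ on $\cN$. Put
\[
D=\{w:\lambda_w\neq0\},\qquad A=\{a\notin D: a\text{ has a neighbor in }D\}.
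\]
Let $K^+$ be the skew-symmetric matrix that is zero on $\cN$ and inverts $K$ on $\cN^\perp$. For $a\in A$ the coordinate vector $\one_a$ lies in $\cN^\perp$, so $\varphi^a=K^+\one_a$ satisfies
\[
K\varphi^a=\one_a,\qquad \varphi^a(a')=-\varphi^{a'}(a)\quad(a'\in A).
\]
For an edge $e=vv'$ let $E_e$ be the matrix with $\psi^{\top}E_e\psi'=\psi(v)\psi'(v')-\psi(v')\psi'(v)$.

\begin{lemma}\label{twoorders}
\begin{enumerate}
\item If $w,w'\in D$ are adjacent, then $\lambda_w$ and $\lambda_{w'}$ are proportional.
\item If $a,a'\in A$ have neighbors $w,w'\in D$ respectively, and $\lambda_w,\lambda_{w'}$ are not proportional, then $\varphi^a(a')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\alpha E_e+\beta E_{e'}$ with $\alpha,\beta$ small. The rank of $K+B$ exceeds that of $K$ by the rank of a Schur complement, which is the bilinear form
\[
\psi^{\top}(B-BK^+B+\cdots)\psi',\qquad\psi,\psi'\in\cN .
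\]
By stability this power series in $\alpha,\beta$ vanishes. Its linear term gives (1). For (2) take $e=wa$ and $e'=w'a'$. Then $E_e\psi=-\psi(w)\one_a$ and $E_{e'}\psi=-\psi(w')\one_{a'}$ for $\psi\in\cN$. So the coefficient of $\alpha\beta$ is
$\pm\varphi^a(a')\bigl(\psi(w)\psi'(w')-\psi(w')\psi'(w)\bigr)$.
\end{proof}

Call $a\in A$ {\it private} if the functionals of its neighbors in $D$ are all proportional, and {\it shared} otherwise. By Lemma \ref{twoorders}(2),
\begin{equation}\label{shared}
\varphi^a(a')=0\quad\text{for every }a\in A\text{ and every shared }a'.
\end{equation}
Consider the graph whose vertices are those of $D$ and the private ones, and whose edges are the edges among them with at least one end in $D$. We call the vertex sets of its components {\it regions}. Within a region, the functionals of the vertices of $D$ are all proportional. A region $Z$ is {\it small} if $m(Z)\leq9$.

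\begin{lemma}\label{smallregion}
If $Z$ is a small region, then $\varphi^a(a')=0$ for all $a\in A$ and $a'\in A\cap Z$.
\end{lemma}

\begin{proof}
Call a face of $Z$ marked if it contains an active mark. Let $\hat Z$ consist of $Z$ and the vertices of $V^*$ in its unmarked faces. Let $\partial Z$ be the set of vertices of $Z$ in the closure of a marked face. Every edge leaving $\hat Z$ starts in $\partial Z$. Put
\[
C=\hat Z\setminus\bigl((A\cap\partial Z)\cup\{a\}\bigr).
\]

We first claim that {\it no choice of weights gives the rectangular matrix $K[\hat Z,C]$ a larger rank than $x$ does.} The edges of $M^*$ cover $C\setminus\partial Z$ inside $G[\hat Z]$. Extend $C\setminus\partial Z$ to a largest subset $C_1$ of $C$ that is coverable in $G[\hat Z]$. For any weights, an independent set of columns of $K[\hat Z]$ extends to a column basis, and so it is coverable. Thus the rank of $K[\hat Z,C]$ is never more than $|C_1|$.

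Now let $X\supset C_1$ be the vertex set of a matching of $G[\hat Z]$. Then $\hat Z\setminus X\subset\partial Z\cup\{a\}$. Each marked face of $Z$ is disjoint from $G[\hat Z]$, so it lies in one face of $X$. Every token of $X$, except possibly $a$, lies in a marked face or in its closure. Hence $t(X)\leq m(Z)+1\leq10$, and $K[X]$ is nonsingular at $x$. So the columns $C_1$ are independent at $x$, which proves the claim.

Choose a neighbor $w\in D\cap Z$ of $a'$, and $\psi\in\cN$ with $\psi(w)\neq0$. No vertex of $\hat Z$ has a neighbor in $D\setminus\hat Z$, and $\psi$ vanishes on $\hat Z\setminus C$. Therefore $\psi|_C$ is a right null vector of $K[\hat Z,C]$.

Next, $K\varphi^a$ vanishes on $C$. A vertex of $C$ with a neighbor outside $\hat Z$ lies in $D\cap Z$. That neighbor is then shared, and $\varphi^a$ vanishes there by \eqref{shared}. Therefore $\varphi^a|_{\hat Z}$ is a left null vector of $K[\hat Z,C]$.

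If a perturbation pairs a left and a right null vector nontrivially, then a small multiple of it increases the rank. So the claim, applied to the weight of $e=wa'$, gives
\[
0=(\varphi^a)^{\top}E_e\psi=-\varphi^a(a')\psi(w).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{stableprop}]
By Lemma \ref{count} at most $g/4$ regions are not small. Vanishing on a given region is one linear condition on $\cN$. So the subspace $\cN'\subset\cN$ of vectors vanishing on all these regions has
\[
\dim\cN'\geq k-g/4 .
\]
Let $D'$ be the union of the supports of the vectors in $\cN'$. It is the union of the sets $D\cap Z$ for certain small regions $Z$, and no edge joins two of these sets. Let $A'\subset A$ be the set of vertices outside $D'$ with a neighbor in $D'$. Put $W=D'\cup A'$ and $R=V^*\setminus W$, and let $q$ be the number of components of $G[W]$.

We compute the corank of $K[V^*\setminus A']$ in two ways. Every vertex of $A'$ is shared or lies in a small region. By \eqref{shared} and Lemma \ref{smallregion}, the vectors $\varphi^a$ for $a\in A'$ vanish on $A'$. So do the vectors of $\cN$. All of them therefore lie in the kernel of $K[V^*\setminus A']$. Since $K\varphi^a=\one_a$, the $\varphi^a$ are independent modulo $\cN$. Thus
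\[
\corank K[V^*\setminus A']\geq k+|A'| .
\]
On the other hand this matrix is block diagonal, with blocks indexed by the sets $D\cap Z\subset D'$ and by $R$. Apply Lemma \ref{closed} to the former and Lemma \ref{switch} to the latter. A vertex whose $M^*$-partner is outside its block has that partner in $A'$, so there are at most $|A'|$ such vertices in total. We obtain
\begin{equation}\label{kbound}
k\leq2|U\cap R|+2q .
\end{equation}

It remains to bound the two terms. Since $K[X_0]$ is nonsingular, a vector of $\cN'$ is determined by its values on $U$, and it vanishes on $R$. Hence
\[
|U\cap R|\leq2g-\dim\cN'\leq2g-k+g/4 .
\]
Let $W'$ be the vertex set of a component of $G[W]$. It contains $D'\cap W'$ together with all its neighbors, so $D'\cap W'\subset(W')^\circ$. Take a vector of $\cN'$ that is nonzero on $W'$. Its restriction to $(W')^\circ$ is a nonzero null vector of $K[(W')^\circ]$. By Lemma \ref{closed}, $m(W')\geq11$, and by Lemma \ref{count}, $q\leq2g/9$.

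Now \eqref{kbound} gives $3k\leq(4+\frac12+\frac49)g\leq5g$. Therefore $\rank K=|X_0|+2g-k\geq|X_0|+g/3$.
\end{proof}

\subsection{An explicit list of weights}\label{listsect}

Let $\Delta$ be a list of vectors in $\{\pm1\}^E$ whose coordinates are uniform and $4$-wise independent when a member is chosen uniformly. Such a list of polynomial size can be constructed in $\NC^2$ \cite{ABI}. The following lemma is proved in the Appendix \S\ref{appendix}.

\begin{lemma}\label{fourwise}
Let $B(y)$ be a real matrix depending linearly on $y\in\BR^E$. If $\rank B(\delta)\leq\rho$ for all $\delta\in\Delta$, then $\rank B(y)\leq3\rho$ for all $y\in\BR^E$.
\end{lemma}

Let $\Delta'$ consist of the members of $\Delta$ and all sums of two of them.

\begin{proposition}\label{listprop}
For some $\delta\in\Delta'$, the $V\times V$ matrix $K(\xi(s)+\tau\delta)$ has rank at least $|X_0|+g/1100$ over $\mathbb Q(s,\tau)$.
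\end{proposition}

\begin{proof}
Let $x^0=\xi(s)$ for a fixed transcendental real $s$. This vector is good, so $K(x^0)[X_0]$ is nonsingular, and we may assume $g>0$.

Suppose a good vector is not stable. Then some minor of larger size is a nonzero polynomial in two of its coordinates. An arbitrarily small change of these two coordinates raises the rank of $K[V^*]$ by at least $2$ and keeps the vector good. Starting at $x^0$ and repeating, we reach a good and stable vector $x^0+y$. Write
\[
\rank K(x^0+y)[V^*]=|X_0|+r .
\]
Then $y$ has at most $r$ nonzero coordinates, and $r\geq g/3$ by Proposition \ref{stableprop}.

Choose $U_1\subset U$ of size $r$ such that $K(x^0+y)[Y]$ is nonsingular, where $Y=X_0\cup U_1$. By the pairing formula \eqref{pairing},
\[
\Pf K(x^0+\tau y)[Y]=\sum_{I\subset Y}\pm\,\tau^{|I|/2}\,\Pf K(y)[I]\,\Pf K(x^0)[Y\setminus I].
\]
The terms with $|I|>2r$ are zero. So this polynomial in $\tau$, which is nonzero at $\tau=1$, vanishes to order at most $r$ at $\tau=0$.

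For $\delta\in\BR^E$, expand the $r\times r$ block of the Schur complement as
\[
S(x^0+\tau\delta)[U_1]=S_0+\tau S_1(\delta)+\tau^2S_2(\delta)+\cdots,
\]
where $S_j$ is homogeneous of degree $j$ in $\delta$. Take $\delta=y$. By \eqref{schur} the determinant of this series vanishes to order at most $2r$. Each vector in the common kernel of $S_0,S_1(y),S_2(y)$ gives a column divisible by $\tau^3$. So that kernel has dimension at most $2r/3$, and
\begin{equation}\label{threeranks}
\rank S_0+\rank S_1(y)+\rank S_2(y)\geq r/3\geq g/9 .
\end{equation}

Let $\rho$ be the largest rank of $S(x^0+\tau\delta)[U_1]$ over $\BR(\tau)$, for $\delta\in\Delta'$. Restrict the series to the common kernel of $S_0,\dots,S_{j-1}(\delta)$, divide by $\tau^j$ and set $\tau=0$. This shows that $S_j(\delta)$ has rank at most $\rho$ on that kernel. Hence, for $\delta\in\Delta'$,
\[
\rank S_0\leq\rho,\qquad\rank S_1(\delta)\leq2\rho,\qquad\rank S_2(\delta)\leq4\rho .
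\]
Lemma \ref{fourwise} gives $\rank S_1(y)\leq6\rho$. The matrix
\[
B(\delta,\delta')=S_2(\delta+\delta')-S_2(\delta)-S_2(\delta')
\]
is bilinear, and has rank at most $12\rho$ on $\Delta\times\Delta$. Applying Lemma \ref{fourwise} to each argument in turn, $S_2(y)=\frac12B(y,y)$ has rank at most $108\rho$. So \eqref{threeranks} yields $115\rho\geq g/9$, and $\rho\geq g/1035$. By \eqref{schur}, some $K(x^0+\tau\delta)[Y]$ has rank $|X_0|+\rho$, and the proposition follows.
\end{proof}

We can now assemble the algorithm. Embeddings are given by the cyclic order of the edges at each vertex.

\begin{theorem}\label{main}
\begin{enumerate}
\item Given a graph with $n$ vertices embedded in an orientable surface of genus $O(\log n)$, the vertex set of a maximum matching, and hence its size, can be computed in $\NC^3$.
\item A maximum matching of a planar graph can be found in $\NC$. The same holds for graphs embedded in any fixed orientable surface.
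\end{enumerate}
\end{theorem}

\begin{proof}
Treat the components separately, and take for each the cellular embedding defined by its cyclic orders; this does not increase the genus. The sets $\gamma_f$ and $\beta_i$ are obtained from spanning trees in $\NC^2$, and $L$ is polynomial in $n$. Start with $X_0=\emptyset$ and repeat the following round.
\begin{enumerate}
\item[(a)] Place the marks and compute an orientation satisfying \eqref{orient}.
\item[(b)] In parallel, compute the rank of $K(\xi(s)+\tau\delta)$ for all $\delta\in\Delta'$ and all integers $0\leq s\leq nL$ and $0\leq\tau\leq n$.
\item[(c)] Select a matrix of largest rank, and replace $X_0$ by the index set of its lexicographically first column basis.
\end{enumerate}
The entries in (b) are rational numbers with polynomially many bits, obtained from Lagrange's formula. Rank is in $\NC^2$ \cite{Mul}. A column belongs to the basis in (c) exactly when it increases the rank of the columns before it. So a round is in $\NC^2$.

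The new $X_0$ indexes a nonsingular principal submatrix, so it is matchable. A nonzero minor of $K(\xi(s)+\tau\delta)$ has degree at most $nL$ in $s$ and at most $n$ in $\tau$, so it is nonzero somewhere on the grid in (b). Proposition \ref{listprop} therefore gives \eqref{progress}, and a round replaces $g$ by at most $(1-1/2200)g$. After $\lceil2200\ln n\rceil$ rounds, $g=0$. This proves (1).

For (2), an embedding of a planar graph can be found in logarithmic space \cite{AM,Rei}. By (1) we obtain a largest matchable set $X_0$. Anari and Vazirani \cite{AV} prove that a perfect matching of a planar graph, or of a graph of bounded genus, can be found in $\NC$ when one exists. Apply their algorithm once, to $G[X_0]$.
\end{proof}

The number of processors is a polynomial of high degree, and we have not tried to reduce it.

\section{Beyond the matching number}

Two related problems reduce to independent calls of Theorem \ref{main}.

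\begin{example}
The Gallai--Edmonds decomposition \cite{LP} is determined by the set of vertices $v$ with $\nu(G-v)=\nu(G)$. All these numbers can be computed at the same time. So for the graphs of Theorem \ref{main}(1) the decomposition is in $\NC^3$, and with it a set attaining the minimum in the Tutte--Berge formula.
\end{example}

\begin{example}
Fix $c$, and suppose that $G-Q$ is planar for some set $Q$ of at most $c$ vertices. We find such a $Q$ by testing all candidates. There are at most $(n+1)^c$ matchings in which every edge meets $Q$. For each of them, find a maximum matching of the planar graph left after deleting $Q$ and the matched vertices. The largest union is a maximum matching of $G$, so this problem is also in $\NC$.
\end{example}

Our argument does not address maximum weight matchings. It also does not extend to arbitrary graphs, for which we have no substitute for Lemma \ref{signlemma}.

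\section{Edge orientation and sign}\label{signsect}

It remains to prove Lemma \ref{signlemma}. Recall that changing the sign of a weight has the same effect on $K$ as reversing the edge.

\begin{proof}[Proof of Lemma \ref{signlemma}]
The set $X$ has $n-|X|+|T|$ tokens, which is even. So the number of faces of $X$ with an odd number of tokens is even, and at most ten. In each of them choose a face $f$ of $G$ and put one new mark in $f$. Reverse the edges in the sum modulo $2$ of the corresponding $\gamma_f$. Then \eqref{orient} holds again, and every face of $X$ now contains an even number of tokens.

Let $M_1,M_2$ be perfect matchings of $G[X]$. Their symmetric difference consists of $b$ disjoint even cycles. Traverse each cycle in some direction, and let $c$ be the total number of edges oriented against the traversal. At unit weights, the ratio of the terms of $M_1$ and $M_2$ in $\Pf K[X]$ is $(-1)^{b+c}$ \cite{Kas}.

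Suppose the symmetric difference is zero in $H_1(\Sigma;\mathbb Z/2)$. Then it bounds a compact subsurface $\Sigma'$, and we traverse the cycles with $\Sigma'$ on the left. Let $v'$, $e'$, $f'$ and $\mu$ be the numbers of vertices, edges, faces and marks in the interior of $\Sigma'$. An interior edge is clockwise on exactly one of its sides. So summing \eqref{orient} over the faces in $\Sigma'$ gives
\[
c+e'+\mu\equiv f'\pmod2 .
\]
Since $\Sigma'$ is orientable with $b$ boundary circles, $v'-e'+f'=\chi(\Sigma')\equiv b \pmod 2$. Hence $b+c\equiv v'+\mu\pmod2$. The interior vertices that belong to $X$ are paired by $M_1$. The other interior vertices and the marks are the tokens in a union of faces of $X$. So $v'+\mu$ is even, and the two terms have the same sign.

Fix $M_1$, and sort the perfect matchings of $G[X]$ by the homology class $\alpha$ of their symmetric difference with $M_1$. We have shown that, at unit weights,
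\[
\Pf K[X]=\sum_\alpha\pm N_\alpha ,
\]
where $N_\alpha$ is the number of matchings in the class $\alpha$, and $N_0>0$. Reversing the edges of a sum $\beta$ of some of the $\beta_i$ multiplies the term of $\alpha$ by $(-1)^{\alpha\cdot\beta}$, up to a sign that does not depend on $\alpha$. The intersection form is nondegenerate, so these are all the characters of $H_1(\Sigma;\mathbb Z/2)$. Therefore one of the $4^h$ resulting sums is nonzero. The reversals we have made altogether are those of one of the $\sigma_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} E.~Allender and M.~Mahajan, {\it The complexity of planarity testing}, Inform. and Comput. 189 (2004).

\bibitem{ABI} N.~Alon, L.~Babai and A.~Itai, {\it A fast and simple randomized parallel algorithm for the maximal independent set problem}, J. Algorithms 7 (1986).

\bibitem{AV} N.~Anari and V.~V.~Vazirani, {\it Planar graph perfect matching is in NC}, J. ACM 67 (2020).

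\bibitem{BJP} M.~Bl\"aser, G.~Jindal and A.~Pandey, {\it A deterministic PTAS for the commutative rank of matrix spaces}, Theory Comput. 14 (2018).

\bibitem{CDKMS} S.~Chakraborty, S.~Datta, A.~Kusre, P.~Mukhopadhyay and A.~Sinhababu, {\it Maximum matching and related problems in catalytic logspace}, arXiv:2604.24275.

\bibitem{CGGRT} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj and T.~Thierauf, {\it Bipartite matching is in NC}, preprint, 2026.

\bibitem{CR} D.~Cimasoni and N.~Reshetikhin, {\it Dimers on surface graphs and spin structures I}, Comm. Math. Phys. 275 (2007).

\bibitem{Cur} R.~Curticapean, {\it Counting matchings with $k$ unmatched vertices in planar graphs}, ESA 2016.

\bibitem{DKKM} S.~Datta, R.~Kulkarni, A.~Kumar and A.~Mukherjee, {\it Planar maximum matching: towards a parallel algorithm}, ISAAC 2018.

\bibitem{EF} J.~Edmonds and D.~R.~Fulkerson, {\it Transversals and matroid partition}, J. Res. Nat. Bur. Standards 69B (1965).

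\bibitem{FGT} S.~Fenner, R.~Gurjar and T.~Thierauf, {\it Bipartite perfect matching is in quasi-NC}, STOC 2016.

\bibitem{GL} A.~Galluccio and M.~Loebl, {\it On the theory of Pfaffian orientations I}, Electron. J. Combin. 6 (1999).

\bibitem{Gee} J.~F.~Geelen, {\it An algebraic matching algorithm}, Combinatorica 20 (2000).

\bibitem{Gur} L.~Gurvits, {\it Classical complexity and quantum entanglement}, J. Comput. System Sci. 69 (2004).

\bibitem{Hoa} T.~M.~Hoang, {\it On the matching problem for special graph classes}, CCC 2010.

\bibitem{KUW} R.~M.~Karp, E.~Upfal and A.~Wigderson, {\it Constructing a perfect matching is in random NC}, Combinatorica 6 (1986).

\bibitem{Kas} P.~W.~Kasteleyn, {\it Graph theory and crystal physics}, in Graph Theory and Theoretical Physics, Academic Press, 1967.

\bibitem{KN} G.~Kempf and L.~Ness, {\it The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979.

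\bibitem{LMN} J.~M.~Landsberg, J.~Morton and S.~Norine, {\it Holographic algorithms without matchgates}, arXiv:0904.0471.

\bibitem{LP} L.~Lov\'asz and M.~D.~Plummer, {\it Matching Theory}, North-Holland, 1986.

\bibitem{Mul} K.~Mulmuley, {\it A fast parallel algorithm to compute the rank of a matrix over an arbitrary field}, Combinatorica 7 (1987).

\bibitem{MVV} K.~Mulmuley, U.~V.~Vazirani and V.~V.~Vazirani, {\it Matching is as easy as matrix inversion}, Combinatorica 7 (1987).

\bibitem{Rei} O.~Reingold, {\it Undirected connectivity in log-space}, J. ACM 55 (2008).

\bibitem{San} P.~Sankowski, {\it NC algorithms for weighted planar perfect matching and related problems}, ICALP 2018.

\bibitem{Ste} J.~R.~Stembridge, {\it Nonintersecting paths, Pfaffians, and plane partitions}, Adv. Math. 83 (1990).

\bibitem{ST} O.~Svensson and J.~Tarnawski, {\it The matching problem in general graphs is in quasi-NC}, FOCS 2017.

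\bibitem{Tes} G.~Tesler, {\it Matchings in graphs on non-orientable surfaces}, J. Combin. Theory Ser. B 78 (2000).

\bibitem{Vaz} V.~V.~Vazirani, {\it NC algorithms for computing the number of perfect matchings in $K_{3,3}$-free graphs and related problems}, Inform. and Comput. 80 (1989).

\end{thebibliography}

\section{Appendix: Rank and limited independence}\label{appendix}

We prove Lemma \ref{fourwise} by the fourth moment method, after putting the matrices in the balanced position familiar from \cite{KN,Gur}.

\begin{proof}[Proof of Lemma \ref{fourwise}]
Write $B(y)=\sum_ey_eB_e$. Fix $y$ with $\rank B(y)=r>0$. Passing to a submatrix, we may assume that the $B_e$ are $r\times r$ and that $\det B(y)\neq0$.

Let $\mathcal O$ be the closure of the set of tuples $(PB_eQ)_e$ with $P,Q\in SL_r(\BR)$. For $(C_e)\in\mathcal O$ we have $\det\sum_ey_eC_e=\det B(y)$, so $0\notin\mathcal O$. We also have $\rank\sum_e\delta_eC_e\leq\rho$ for every $\delta\in\Delta$.

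Choose $(C_e)\in\mathcal O$ minimizing $\sum_e\tr(C_eC_e^{\top})$. The set $\mathcal O$ is invariant under both actions of $SL_r(\BR)$. Differentiating along them shows that $\sum_eC_eC_e^{\top}$ and $\sum_eC_e^{\top}C_e$ are orthogonal to all traceless matrices, so they are scalar. They have the same positive trace, and after rescaling both are the identity.

Let $C=\sum_e\delta_eC_e$, with $\delta$ uniform in $\Delta$. Then $\mathbb E\tr(CC^{\top})=r$. By $4$-wise independence,
\[
\mathbb E\tr\bigl((CC^{\top})^2\bigr)\leq\sum_{e,f}\Bigl(\tr(C_eC_e^{\top}C_fC_f^{\top})+\tr(C_eC_f^{\top}C_fC_e^{\top})+\tr\bigl((C_eC_f^{\top})^2\bigr)\Bigr).
\]
The inequality arises because the terms with four equal indices, which are nonnegative, are counted three times. The first two sums equal $r$. The third is at most the second, since $\tr(H^2)\leq\tr(HH^{\top})$ for every real matrix $H$. So the fourth moment is at most $3r$.

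As $C$ has rank at most $\rho$, we have $\tr(CC^{\top})^2\leq\rho\,\tr\bigl((CC^{\top})^2\bigr)$, where the left side is the square of the trace. Taking expectations and using Jensen's inequality gives $r^2\leq3\rho r$.
\end{proof}

\end{document}
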